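\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\operatorname{LL}}
\newcommand{\LD}{\operatorname{LD}}

\begin{document}

\title{The Looijenga--Deligne map in singularity theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1974 Looijenga asked whether a morsification of a simple singularity is determined by its critical values and its distinguished basis of vanishing cycles. Deligne gave a positive answer, which Hertling and Roucairol extended to the simple elliptic singularities. We answer the question positively for the small morsifications of every isolated hypersurface singularity. We then prove that the critical values and the Dynkin diagrams of small morsifications determine the singularity itself up to right equivalence. Finally, we show that the corresponding existence statement characterizes the simple singularities. For any other singularity the critical values are asymptotically confined to a proper algebraic set of shapes.
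\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The map that sends a deformation of a singularity to the set of its critical values was introduced by Looijenga \cite{Lo} and Lyashko \cite{Ly}. They proved that for a simple singularity it is a finite branched covering. Looijenga went on to ask whether vanishing cycles tell the sheets of this covering apart. Once the critical values and a system of paths leading to them are fixed, every morsification with these critical values produces a distinguished basis of the Milnor lattice. Does the basis determine the morsification? For functions of one variable this is essentially the uniqueness part of Riemann's existence theorem. Looijenga settled the case $A_\mu$. Deligne \cite{De} settled all simple singularities by counting the distinguished bases and comparing their number with the degree of the covering.

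Hertling and Roucairol \cite{HR} defined the corresponding map for an arbitrary isolated singularity and named it the Looijenga--Deligne map. They proved that it is a bijection for the three simple elliptic families, after enlarging the base of the deformation to a thickened moduli space of marked singularities. In their terminology, this space is an atlas of Stokes data. Their proof rests on Jaworski's theorem \cite{Ja} that the critical values still define a finite covering for these families. No such theorem is available in general: there are infinitely many Dynkin diagrams \cite{Eb}, and a motion of the critical values need not lift to the space of deformations (see the problems in \cite[\S1]{Va}). We know of no published proof of injectivity beyond the simple and the simple elliptic singularities.

We prove injectivity for all isolated hypersurface singularities, first near one singularity and then along the moduli space of marked singularities. The second step requires a Torelli theorem which compares the morsifications of two different singularities. We also show that the other half of the theorem of Looijenga and Lyashko does not generalize: if the singularity is not simple, then almost no shape is taken by the critical values of arbitrarily small morsifications.

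The proof of injectivity uses no covering property and no counting. The quotient of the period matrices of two deformations is a single-valued function on an annulus. If the deformations are morsifications with the same Stokes data, then the quotient extends to the disk. The extension property is an analytic condition that makes sense for degenerate deformations too, so it can be studied at the origin with the implicit function theorem. The first step is an elementary counterpart of Dubrovin's reconstruction of a semisimple Frobenius manifold from its monodromy data \cite{Du}. The computation at the origin is the one behind the local Torelli theorems of M. Saito \cite{SaM} and Hertling \cite{He1} for the $\mu$-constant stratum, applied here in all directions of the base.

\section{Statement of the main results}

\subsection{Singularity theory}
Let $f:(\C^{n+1},0)\to(\C,0)$ have an isolated critical point, and let $J_f$ be its Jacobian algebra, of dimension $\mu$. Choose germs $\phi_1=1,\phi_2,\dots,\phi_\mu$ whose classes form a basis of $J_f$, and consider the miniversal deformation
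\[
F(x,t)=F_t(x)=f(x)+\sum_{i=1}^\mu t_i\phi_i(x).
\]
We fix a Milnor ball in $\C^{n+1}$, a disk $\Delta=\{|\lambda|<\epsilon\}$, and a ball $B_f\subset\C^\mu$ centered at $0$, each sufficiently small with respect to the previous one. For $t\in B_f$ the function $F_t$ has $\mu$ critical points in the Milnor ball, counted with multiplicities. We assume that its critical values $u_i(t)$ satisfy $|u_i(t)|<\epsilon/2$. Put
\[
D(t,\lambda)=\prod_{i=1}^\mu(\lambda-u_i(t)).
\]
Outside the discriminant $\{D=0\}\subset B_f\times\Delta$, the level sets $X_{t,\lambda}$ of $F_t$ in the Milnor ball form a locally trivial fibration. The \emph{Milnor lattice} is the reduced homology group $Q_f=\widetilde H_n(X_{t,3\epsilon/4};\mathbb Z)$. It does not depend on $t$, and it carries the intersection form $(\ |\ )$.

The \emph{Lyashko--Looijenga map} $\LL_f:B_f\to\C^\mu$ sends $t$ to the monic polynomial $D(t,\cdot)$. We say that $t$ is a \emph{morsification} if the $u_i(t)$ are pairwise distinct. The set $B'_f$ of morsifications is the complement of a proper analytic subset, and the $u_i$ are local coordinates on it. These facts and those of the next subsection can be found in \cite[Part I]{AGV2} and \cite[\S2]{HR}.

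\subsection{Stokes data}
Let $t\in B_f'$. A \emph{vanishing path} is a path in $\C$ that comes from $+\infty$ along the real axis and ends at a critical value of $F_t$, without meeting a critical value earlier. It can be deformed to a path that enters $\Delta$ along the real axis and stays there, so it determines a vanishing cycle $\pm\delta\in Q_f$. The \emph{Stokes data} of $t$ consist of the critical values and of this assignment of cycles to paths. A distinguished system of paths yields a \emph{distinguished basis} $\delta_1,\dots,\delta_\mu$ of $Q_f$, defined up to the signs of its members. The numbers $(\delta_i|\delta_j)$ form its Dynkin diagram, which is connected \cite{Ga}.

Let $g$ be another singularity with the same $n$ and $\mu$, and let $G(x,s)$, $s\in B_g$, be its miniversal deformation. We use the same $\epsilon$ for both. An isomorphism $\psi:Q_f\to Q_g$ \emph{matches} $t\in B_f'$ with $s\in B_g'$ if $\LL_f(t)=\LL_g(s)$, $\psi$ preserves the intersection forms, and $\psi$ maps the vanishing cycle of $F_t$ along each path to the vanishing cycle of $G_s$ along the same path, up to sign. We will use the following properties.

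\begin{itemize}
\item[(M1)] It is enough to check the last condition on one distinguished system of paths. Indeed, $\psi$ then intertwines the Picard--Lefschetz transformations, hence the monodromy representations, and every vanishing path is homotopic to a loop followed by a path of the system. Thus a matching exists if and only if $t$ and $s$ have the same critical values and, for suitable signs, the same Dynkin diagram. It is unique up to a common sign, because the diagram is connected.
\item[(M2)] If $(t,s)$ moves continuously through pairs of morsifications with equal critical values, then its matchings do not change.
\item[(M3)] Replacing $F$ by $F+y^2$ does not change $\LL_f$. There is an isomorphism $Q_f\cong Q_{f+y^2}$, independent of $t$, that preserves the vanishing cycles along all paths. It multiplies the numbers $(\delta_i|\delta_j)$, $i<j$, by a sign depending only on $n$. Hence the matchings are unchanged when a square is added to both $f$ and $g$.
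\end{itemize}

\subsection{The Looijenga--Deligne map}
Fix a configuration $u$ of $\mu$ distinct points and a distinguished system of paths for it. The \emph{Looijenga--Deligne map} (see \cite[(1.4)]{HR}) is
\[
\LD_u:\ \LL_f^{-1}(u)\longrightarrow\{\text{distinguished bases of }Q_f\}/\{\pm1\}^\mu .
\]
Our first result answers Looijenga's question.

\begin{theorem}\label{t1}
For every isolated hypersurface singularity $f$ there is a neighborhood $U\subset B_f$ of $0$ such that $\LD_u$ is injective on $U\cap\LL_f^{-1}(u)$ for all $u$. In other words, a morsification in $U$ is determined by its Stokes data.
\end{theorem}

\subsection{Comparing two singularities}
An \emph{isomorphism of deformations} from $F$ to $G$ is a biholomorphic germ $(x,t)\mapsto(\varphi(x,t),h(t))$, fixing the origin, such that
\[
G(\varphi(x,t),h(t))=F(x,t).
\]
In particular $\varphi(\cdot,0)$ is a right equivalence of $f$ and $g$. It induces an isomorphism $\varphi_*:Q_f\to Q_g$.

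\begin{theorem}\label{t2}
Let $f$ and $g$ be isolated singularities with the same $n$ and $\mu$. There are neighborhoods $U\subset B_f$ and $V\subset B_g$ of the origins, and a finite, possibly empty, set of isomorphisms of deformations $(\varphi,h)$ with $h$ defined on $U$, with the following property. If $\psi$ matches $t\in U$ with $s\in V$, then
\[
s=h(t)\quad\text{and}\quad\psi=\pm\varphi_*
\]
for one of these isomorphisms. In particular, if $f$ and $g$ have arbitrarily small morsifications with the same critical values and the same Dynkin diagram, then they are right equivalent.
\end{theorem}

The set of Dynkin diagrams is constant in a $\mu$-constant family, so it is the critical values that record the moduli. Theorem \ref{t2} should be compared with Hertling's Torelli conjecture \cite{He1,He2}, which says that the Brieskorn lattice of $f$ alone determines $f$ within its $\mu$-homotopy class. Our hypothesis involves the morsifications, and we do not prove that conjecture.

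Let us fix a reference singularity with Milnor lattice $Q$. Following \cite{He2}, a \emph{marked singularity} is a singularity $f$ in its $\mu$-homotopy class together with an isomorphism $\pm\rho_f:Q_f\to Q$ preserving the Seifert form, and therefore the intersection form. Two marked singularities $f$ and $g$ are equivalent if some right equivalence $\varphi$ satisfies $\rho_f=\pm\rho_g\varphi_*$.

By a \emph{thickening} we mean a second countable complex manifold $M$ with a holomorphic map $\LL:M\to\C^\mu$, and with Stokes data taking values in $Q$ at the points where $\LL$ has simple roots, subject to two conditions. First, near each point $m$ of $M_0=\LL^{-1}(0)$ these data come from a miniversal deformation of a marked singularity, with $m$ as the origin. Second, different points of $M_0$ give inequivalent marked singularities. This is the structure of the thickened moduli spaces discussed in \cite[\S\S3.3--3.4]{HR}.

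\begin{corollary}\label{c1}
In every thickening there is a neighborhood of $M_0$ in which the morsifications are determined by their Stokes data.
\end{corollary}

For the simple and the simple elliptic singularities the weighted scaling contracts the whole thickening to $M_0$. In these cases Corollary \ref{c1} therefore gives back the injectivity statements of \cite{De} and \cite{HR}.

\subsection{The shapes of the critical values}
Let $\PP=\PP(1,2,\dots,\mu)$ be the space of monic polynomials of degree $\mu$, other than $\lambda^\mu$, modulo the rescaling of their roots. If $\LL_f(t)\ne0$, we call its class in $\PP$ the \emph{shape} of $t$. Let $\Lambda_f\subset\PP$ be the set of all limits of shapes along sequences $t\to0$.

\begin{theorem}\label{t3}
The set $\Lambda_f$ is a closed algebraic subset of $\PP$. It is equal to $\PP$ if and only if $f$ is simple.
\end{theorem}

Hence $\LL_f$ maps every neighborhood of $0$ onto a neighborhood of $0$ only when $f$ is simple. For any other $f$ and any compact set $K\subset\PP\setminus\Lambda_f$, the domain of $\LD_u$ is empty for all $u$ with shape in $K$, once $B_f$ is small enough.

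\section{The period matrices}

In Sections \ref{s:disc}--\ref{s:trans} we assume that $n$ is even and $n\geq2$. We write $\Omega^k$ for the germs of holomorphic $k$-forms at $0\in\C^{n+1}$.

\subsection{Periods near the discriminant}\label{s:disc}
Choose a basis $\gamma_1,\dots,\gamma_\mu$ of $Q_f$. For an $n$-form $\eta$ on the Milnor ball, let $\int\eta$ be the row of its integrals over the parallel transports of the $\gamma_j$. It is a multivalued holomorphic function of $(t,\lambda)$ outside the discriminant. We use the same notation for the Gelfand--Leray form $\omega/dF$ of an $(n+1)$-form $\omega$. The following results are classical.

\begin{itemize}
\item[(P1)] One has $\partial_\lambda\int\eta=\int d\eta/dF$ and $\partial_{t_i}\int\eta=-\int\phi_i\,d\eta/dF$ \cite[Ch.~10]{AGV2}.
\item[(P2)] (Varchenko's determinant theorem \cite[\S12.1]{AGV2}.) For $\eta_1,\dots,\eta_\mu\in\Omega^n$, the square of the determinant of the rows $\int\eta_i$ at $t=0$ is holomorphic in $\lambda$. It vanishes at $\lambda=0$ to order at least $\mu(n+1)$, and equality holds for suitable forms.
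\item[(P3)] (Brieskorn \cite{Br}, Sebastiani \cite{Se}.) If $\omega\in\Omega^{n+1}$ and $\int\omega/df=0$, then $\omega\in df\wedge d\Omega^{n-1}$.
\end{itemize}

We fix forms $\eta_i$ for which equality holds in (P2), and take the Milnor ball so small that they are defined on it. Let $P_f(t,\lambda)$ be the matrix with rows $\int\eta_i$.

Consider a point $(t,u_i(t))$ of the discriminant with $t\in B_f'$, and let $\delta$ be the cycle vanishing there. By Stokes' formula in Morse coordinates, $\int_\delta\eta$ is $(\lambda-u_i)^{(n+1)/2}$ times a holomorphic function of $(t,\lambda)$. A class orthogonal to $\delta$ is represented by a cycle that avoids a small ball around the critical point, so its periods are holomorphic. Since $n$ is even, $(\delta|\delta)=\pm2$. Hence $\delta$ and a basis of $\delta^\perp$ form a basis of $Q_f\otimes\mathbb Q$, and in this basis
\begin{equation}\label{local}
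P_f=M_f\cdot\operatorname{diag}\big((\lambda-u_i)^{(n+1)/2},1,\dots,1\big),
\end{equation}
where the matrix $M_f$ is holomorphic.

\begin{lemma}\label{det}
After shrinking $\epsilon$ and then $B_f$, the quotient $(\det P_f)^2/D^{n+1}$ is holomorphic and nowhere zero on $B_f\times\Delta$. In particular, $P_f$ is invertible outside the discriminant, and the matrix $M_f$ in \eqref{local} is invertible.
\end{lemma}
\proof
The quotient is single-valued, because the monodromy matrices have determinant $\pm1$. By \eqref{local} it is holomorphic at the points of the discriminant lying over $B_f'$. The other points of the discriminant form a set of codimension at least $2$ in $B_f\times\Delta$, so the quotient is holomorphic everywhere. Its value at $(0,0)$ is non-zero, by (P2) and $D(0,\lambda)=\lambda^\mu$.
\qed

\subsection{The Brieskorn lattice}
Let $H_f$ be the set of the rows $\int\eta$ at $t=0$, $\eta\in\Omega^n$, considered as multivalued germs at $\lambda=0$. It is a $\C\{\lambda\}$-module, because $c(\lambda)\int\eta=\int c(f)\eta$. The rows of $P_f(0,\lambda)$ form a basis of $H_f$. Indeed, the entries of $(\int\eta)P_f^{-1}$ are single-valued, and by Cramer's rule and (P2) their squares are holomorphic at $0$.

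\begin{lemma}\label{KS}
Let $a\in T_0B_f$. If all rows of $\partial_aP_f(0,\lambda)$ belong to $H_f$, then $a=0$.
\end{lemma}
\proof
We first note that, for $\omega\in\Omega^{n+1}$,
\begin{equation}\label{jac}
\int\omega/df\in H_f\quad\Longrightarrow\quad\omega\in df\wedge\Omega^n.
\end{equation}
Indeed, if $\int\omega/df=\int\eta$, then (P3) applies to $\omega-df\wedge\eta$.

Write $a=\sum a_i\partial_{t_i}$ and put $\phi=\sum a_i\phi_i$. By (P1) and \eqref{jac}, the hypothesis gives $\phi\,d\eta_i\in df\wedge\Omega^n$ for all $i$. Let $\eta=x_0\,dx_1\wedge\dots\wedge dx_n$, so that $d\eta=dx$ is the standard volume form, and write $\int\eta=\sum c_i(\lambda)\int\eta_i$ with $c_i\in\C\{\lambda\}$. Differentiating with respect to $\lambda$, we get
\[
\int\Big(dx-\sum_i c_i(f)\,d\eta_i\Big)\Big/df=\sum_i c_i'(\lambda)\int\eta_i\ \in\ H_f .
\]
By \eqref{jac}, $dx\equiv\sum c_i(f)\,d\eta_i$ modulo $df\wedge\Omega^n$. Therefore $\phi\,dx\in df\wedge\Omega^n$. This means that $\phi=0$ in $J_f$, that is, $a=0$.
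\qed

\subsection{The transition matrix}\label{s:trans}
Let $\psi:Q_f\to Q_g$ be an isomorphism that intertwines the classical monodromy operators. We define $P_g$ using the basis $\psi(\gamma_j)$, and we assume that Lemma \ref{det} holds for both $f$ and $g$. On the annulus $A=\{\epsilon/2<|\lambda|<\epsilon\}$ the two period matrices have the same monodromy. Hence
\[
C(t,s,\lambda)=P_g(s,\lambda)P_f(t,\lambda)^{-1}=\sum_{k\in\mathbb Z}C_k(t,s)\lambda^k
\]
is single-valued and holomorphic on $B_f\times B_g\times A$. It does not depend on the basis $\gamma_j$. We define the closed analytic set
\[
Z_\psi=\{(t,s)\in B_f\times B_g\ :\ C_k(t,s)=0\text{ for all }k<0\}.
\]

\begin{lemma}\label{inZ}
If $\psi$ matches $t$ with $s$, then $(t,s)\in Z_\psi$.
\end{lemma}
\proof
Since $\psi$ intertwines the monodromy representations, $C(t,s,\cdot)$ extends to a single-valued function on $\Delta\setminus\{u_1,\dots,u_\mu\}$. Near $u_i$ we use a basis adapted to the vanishing cycle as in \eqref{local}. Its image under $\psi$ is adapted to the vanishing cycle of $G_s$. The diagonal factors cancel and $C=M_gM_f^{-1}$, which is holomorphic at $u_i$ by Lemma \ref{det}.
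\qed

\begin{lemma}\label{tangent}
Assume that $(0,0)\in Z_\psi$. Let $(a,b)\in T_0B_f\oplus T_0B_g$ be annihilated by the differentials at $(0,0)$ of all $C_k$ with $k<0$. Then $a=0$ if and only if $b=0$.
\end{lemma}
\proof
The matrix $C^0=C(0,0,\cdot)$ is holomorphic on $\Delta$. By Lemma \ref{det} its determinant has no zeros. Therefore $H_f=H_g$. By hypothesis, the derivative $\dot C$ of $C$ at $(0,0)$ in the direction $(a,b)$ is also holomorphic on $\Delta$. Differentiating $P_g=CP_f$ gives
\[
\partial_bP_g=\dot C\,P_f+C^0\,\partial_aP_f .
\]
This identity holds on $A$, hence on the punctured disk by analytic continuation. If $a=0$, then the rows of $\partial_bP_g$ lie in $H_f=H_g$. If $b=0$, then the rows of $\partial_aP_f=-(C^0)^{-1}\dot CP_f$ lie in $H_f$. In both cases Lemma \ref{KS} gives the conclusion.
\qed

\subsection{The matched pairs near the origin}
From now on $n$ is arbitrary.

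\begin{proposition}\label{graph}
Let $\psi:Q_f\to Q_g$ be an isomorphism. There are a ball $U_\psi\subset B_f$ centered at $0$ and a neighborhood $V_\psi\subset B_g$ of $0$ for which one of the following holds.
\begin{enumerate}
\item No pair in $U_\psi\times V_\psi$ is matched by $\psi$.
\item There is a holomorphic map $h:U_\psi\to V_\psi$ such that $h(0)=0$, $dh(0)$ is invertible, and $\LL_g\circ h=\LL_f$. The pairs in $U_\psi\times V_\psi$ matched by $\psi$ are exactly the pairs $(t,h(t))$ with $t\in U_\psi\cap B_f'$.
\end{enumerate}
\end{proposition}
\proof
By (M3) we may assume that $n$ is even and $n\ge2$. If $\psi$ does not intertwine the classical monodromies, then it matches no pair. If it does, but $(0,0)\notin Z_\psi$, then we choose $U_\psi\times V_\psi$ disjoint from $Z_\psi$, and (1) holds by Lemma \ref{inZ}.

Assume that $(0,0)\in Z_\psi$. By Lemma \ref{tangent}, the differentials with respect to $s$ of the entries of the $C_k$, $k<0$, span $T_0^*B_g$. Choose $\mu$ entries for which these differentials are independent. The implicit function theorem gives $U_\psi$, $V_\psi$ and $h:U_\psi\to V_\psi$, with $h(0)=0$, such that the common zero set of the chosen entries in $U_\psi\times V_\psi$ is the graph of $h$. By Lemma \ref{inZ}, every pair in $U_\psi\times V_\psi$ matched by $\psi$ lies on this graph.

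If there is no such pair, we are in case (1). Otherwise let $(t_0,s_0)$ be one. The critical values are local coordinates at both $t_0$ and $s_0$. So for each $t$ near $t_0$ there is a point $s$ near $s_0$ with the same critical values, and by (M2) $\psi$ matches $t$ with $s$. Thus $s=h(t)$, and the equations
\[
\LL_g(h(t))=\LL_f(t),\qquad C_k(t,h(t))=0\quad(k<0)
\]
hold for all $t$ near $t_0$. By the identity theorem they hold on all of $U_\psi$. Differentiating the last equations at $0$, we see that Lemma \ref{tangent} applies to every vector $(a,dh(0)a)$. Hence $dh(0)$ is invertible. Finally, $U_\psi\cap B_f'$ is connected, so by (M2) $\psi$ matches each of its points $t$ with $h(t)$.
\qed

\subsection{Proof of Theorem \ref{t1}}
Apply Proposition \ref{graph} with $G=F$ and $\psi=\operatorname{id}$, and put $U=U_\psi\cap V_\psi$. The identity matches every morsification with itself. Therefore we are in case (2), and $h(t)=t$ for all $t\in U\cap B_f'$. Suppose that $t,s\in U\cap\LL_f^{-1}(u)$ have the same image under $\LD_u$. By (M1) the identity matches $t$ with $s$. Hence $s=h(t)=t$.
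\qed

\section{The Torelli theorem}

The neighborhoods in Proposition \ref{graph} depend on $\psi$, and there may be infinitely many isomorphisms $Q_f\to Q_g$ that preserve the intersection and the Seifert forms. We show that only finitely many of them can occur as matchings.

\subsection{Finiteness of the matchings}

\begin{lemma}\label{finite}
Let $K_f\subset B_f$ and $K_g\subset B_g$ be closed balls centered at the origins. Only finitely many isomorphisms $\psi$ match an interior point of $K_f$ with an interior point of $K_g$.
\end{lemma}
\proof
Let $W_f\subset K_f$ be the set of the points whose $\mu$ critical values have pairwise distinct imaginary parts. For $t\in W_f$, draw the horizontal rays going to the right from the critical values, and join them to the real axis far to the right. This is a distinguished system of paths, and it varies continuously with $t$. The resulting \emph{standard basis} of $Q_f$ is locally constant on $W_f$ up to signs.

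The monic polynomials whose roots have distinct imaginary parts form a semialgebraic set, by the Tarski--Seidenberg theorem. Hence $W_f$ is a relatively compact semianalytic subset of $B_f$. Such a set has finitely many connected components \cite[\S2]{BM}. So there are only finitely many standard bases of $Q_f$, and the same is true for $Q_g$.

Suppose that $\psi$ matches two interior points. Moving their common critical values slightly and using (M2), we may assume that the points lie in $W_f$ and $W_g$. Then $\psi$ maps a standard basis to a standard basis up to signs, which leaves finitely many possibilities.
\qed

\subsection{Proof of Theorem \ref{t2}}
Let $\Psi$ be the finite set of isomorphisms in Lemma \ref{finite}. Let $U$ be the intersection of the interior of $K_f$ with the sets $U_\psi$, $\psi\in\Psi$, and define $V$ in the same way. If $\psi$ matches $t\in U$ with $s\in V$, then $\psi\in\Psi$ and case (2) of Proposition \ref{graph} holds for $\psi$. So $s=h(t)$, where $h$ depends only on $\psi$.

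Since $dh(0)$ is invertible, $G(x,h(t))$ is a miniversal deformation of $g$. It has the same critical values as $F(x,t)$ for every $t$. By Proposition \ref{gen} in the Appendix, $h$ is part of an isomorphism of deformations $(\varphi,h)$. We fix one such $\varphi$ for each $\psi$.

Let $t'$ be a morsification sufficiently close to $0$. The map $\varphi(\cdot,t')$ carries the vanishing cycles of $F_{t'}$ to those of $G_{h(t')}$, so $\varphi_*$ matches $t'$ with $h(t')$. By Proposition \ref{graph}, so does $\psi$. Hence $\psi=\pm\varphi_*$ by (M1). The last assertion of the theorem follows from the first one and (M1).
\qed

\subsection{Proof of Corollary \ref{c1}}
Let $R\subset M\times M$ be the closure of the set of pairs of different morsifications with the same Stokes data. It is a symmetric set. We claim that it does not meet $M_0\times M$.

Suppose that $(m,m')\in R$ and $m\in M_0$. Then $\LL(m')=\LL(m)=0$, so $m'\in M_0$. The case $m=m'$ is excluded by Theorem \ref{t1}. If $m\ne m'$, let $f$ and $g$ be the corresponding marked singularities. The isomorphism $\rho_g^{-1}\rho_f$ matches arbitrarily small morsifications of $f$ and $g$. By Theorem \ref{t2} it is induced, up to sign, by a right equivalence. So the marked singularities are equivalent, which contradicts the definition of a thickening. The claim is proved.

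Write $M_0$ as a union of compact sets $K_1,K_2,\dots$. We choose inductively compact neighborhoods $N_i$ of $K_i$ in $M$ such that $N_i\times(N_1\cup\dots\cup N_i)$ is disjoint from $R$. This is possible, because by the claim the compact set $K_i\times(N_1\cup\dots\cup N_{i-1}\cup K_i)$ is disjoint from the closed set $R$. Then $N=\bigcup_iN_i$ is a neighborhood of $M_0$, and $N\times N$ is disjoint from $R$ by symmetry.
\qed

\section{The limit shapes}

\subsection{Arcs of constant shape}

\begin{lemma}\label{arc}
Let $\tau\mapsto t(\tau)$ be a holomorphic arc in $B_f$ with $t(0)=0$. Assume that the critical values of $F_{t(\tau)}$ are $\tau^Nc_1,\dots,\tau^Nc_\mu$, where $N\ge1$ and the $c_i$ are pairwise distinct constants.
\begin{enumerate}
\item The class of $f$ in $J_f$ is zero.
\item Suppose that $f$ is weighted homogeneous of degree $1$ and that $\phi_i$ is a monomial of weighted degree $d_i$ for each $i$. Then $t_i(\tau)$ vanishes identically whenever $d_i\ge1$.
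\end{enumerate}
\end{lemma}
\proof
Put $\widetilde F(x,\tau)=F(x,t(\tau))$. The quotient of $\C\{x,\tau\}$ by the ideal $I=(\partial_{x_0}\widetilde F,\dots,\partial_{x_n}\widetilde F)$ is a free $\C\{\tau\}$-module with basis $\phi_1,\dots,\phi_\mu$. The derivative of a critical value with respect to $\tau$ is the value of $\partial_\tau\widetilde F$ at the critical point. Therefore $\tau\partial_\tau\widetilde F-N\widetilde F$ vanishes at all critical points for $\tau\neq0$. These points are non-degenerate and the module is free, so
\begin{equation}\label{euler}
\tau\partial_\tau\widetilde F-N\widetilde F\in I.
\end{equation}
Setting $\tau=0$ gives (1).

In the situation of (2), Euler's formula gives $\widetilde F\equiv\sum_i(1-d_i)t_i(\tau)\phi_i$ modulo $I$. Hence \eqref{euler} is equivalent to the equations $\tau t_i'(\tau)=N(1-d_i)t_i(\tau)$. If $t_i(\tau)$ is not identically zero, then its order of vanishing at $0$ equals $N(1-d_i)$. This order is positive, so $d_i<1$.
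\qed

\subsection{Proof of Theorem \ref{t3}}
Let $\Gamma\subset B_f\times\PP$ be the closure of the graph of the meromorphic map that sends $t$ to its shape. It is an irreducible analytic set of dimension $\mu$, and its fiber over $0\in B_f$ is $\Lambda_f$. By Chow's theorem $\Lambda_f$ is algebraic. If $f$ is simple, then $\LL_f$ is finite \cite{Lo}, hence open, and $\Lambda_f=\PP$.

Conversely, assume that $\Lambda_f=\PP$. Let $\Gamma_0$ be the part of $\Gamma$ lying over $\LL_f^{-1}(0)$. It is a proper analytic subset of $\Gamma$, so its dimension is at most $\mu-1$. Therefore $\{0\}\times\PP$ is one of its irreducible components. For all $c$ outside a proper algebraic subset of $\PP$ the following two conditions hold: $\Gamma_0$ coincides with $\{0\}\times\PP$ near $(0,c)$, and $c$ is represented by distinct points $c_1,\dots,c_\mu$ with sum $1$.

Fix such a point $c$. It is a smooth point of $\PP$, so $\Gamma\cap(B_f\times\{c\})$ is cut out in $\Gamma$ by $\mu-1$ equations. Hence it contains a curve through $(0,c)$, and near $(0,c)$ this curve meets $\Gamma_0$ at no other point. Parametrizing one of its branches, we get an arc $t(\tau)$ with $t(0)=0$ whose points have shape $c$ for $\tau\ne0$. The sum of the critical values is a non-zero holomorphic function of $\tau$ that vanishes at $0$. After a change of the parameter it is equal to $\tau^N$, and then the critical values are $\tau^Nc_i$.

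By Lemma \ref{arc}(1) and K. Saito's theorem \cite{SaK1}, $f$ is weighted homogeneous with positive weights in suitable coordinates. The set $\Lambda_f$ depends neither on the coordinates nor on the choice of the miniversal deformation. So we may assume from the beginning that we are in the situation of Lemma \ref{arc}(2). Then all the arcs just constructed lie in the subspace
\[
T=\{t\ :\ t_i=0\text{ whenever }d_i\ge1\}.
\]
Thus, for almost every $c$, the set $\LL_f(T\cap B_f)$ contains all sufficiently small multiples of the configuration $c$. By Fubini's theorem this set has positive measure in $\C^\mu$. Hence $\dim T=\mu$, that is, $d_i<1$ for all $i$. A weighted homogeneous singularity of degree $1$ whose Jacobian algebra is concentrated in degrees less than $1$ is simple (see \cite{SaK2} and \cite[Part II]{AGV1}).
\qed

\appendix
\section{Equivalence of generating families}

The next statement is a holomorphic form of H\"ormander's theorem on the equivalence of phase functions \cite{Ho} (see also \cite[\S19]{AGV1}). Closely related results are in \cite{Wi} and \cite[Ch.~5]{He1}. We include a proof, because we need an equivalence that induces a prescribed map on the base. A deformation is called miniversal here if its derivatives with respect to the parameters at $t=0$ form a basis of the Jacobian algebra.

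\begin{proposition}\label{gen}
Let $F(x,t)$ and $G(x,t)$ be miniversal deformations of two isolated singularities in the same number of variables, with the same base $(B,0)$. Assume that $F_t$ and $G_t$ have the same critical values, with multiplicities, for all $t$. Then there is a biholomorphic germ $(x,t)\mapsto(\varphi(x,t),t)$, fixing the origin, such that $G(\varphi(x,t),t)=F(x,t)$.
\end{proposition}
\proof
By the Morse lemma with parameters we may split off sums of squares from $F$ and $G$. We are left with deformations in $r$ and $r'$ variables whose Hessians in $x$ vanish at the origin. It is enough to prove that $r=r'$ and that the statement holds for these deformations.

The Jacobian ideal of $F_0$ is now contained in the square of the maximal ideal. By miniversality, the matrix $(\partial_{x_i}\partial_{t_k}F)(0)$ has rank $r$. This has three consequences. The critical set $\Sigma_F=\{\nabla_xF=0\}$ is smooth of dimension $\mu$, and its ideal is generated by the $\partial_{x_i}F$. The kernel of $T_0\Sigma_F\to T_0B$ is the whole $x$-space $\C^r$. Finally, the map
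\[
j_F:\Sigma_F\to T^*B\times\C,\qquad(x,t)\mapsto(t,d_tF,F)
\]
is an embedding of germs. Over a morsification $t$, the image of $j_F$ consists of the points $(t,du_i,u_i)$. Since $\Sigma_F$ is finite over $B$, such points are dense in the image. The same statements hold for $G$, so $j_F$ and $j_G$ have the same image.

Consequently $\chi=j_G^{-1}\circ j_F:\Sigma_F\to\Sigma_G$ is an isomorphism over $B$. Its differential maps $\C^r$ isomorphically to $\C^{r'}$, so $r=r'$. Extend the $x$-components of $\chi$ to holomorphic functions of $(x,t)$. They define a change of the coordinates $x$ depending on $t$. After composing $G$ with it, we have $\Sigma_G=\Sigma_F$, and $G-F$ vanishes on $\Sigma_F$ together with all its first derivatives. Therefore
\[
G=F+(\nabla_xF)^{T}a\,\nabla_xF
\]
for some holomorphic matrix $a(x,t)$.

By Taylor's formula,
\[
F(x+w,t)=F(x,t)+(\nabla_xF)^Tw+w^Tb(x,t,w)\,w,\qquad b(0,0,0)=0 .
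\]
Hence $G(x,t)=F(x+W\nabla_xF,t)$, provided that the matrix $W(x,t)$ satisfies
\[
W+W^Tb(x,t,W\nabla_xF)\,W=a(x,t).
\]
At $(x,t)=(0,0)$ the left hand side is equal to $W$ for every $W$. So the implicit function theorem provides a holomorphic solution. The map $x\mapsto x+W\nabla_xF$ fixes the origin for $t=0$, and its differential there is the identity, because the Hessian of $F_0$ vanishes. Inverting this map completes the proof.
\qed

\end{document}
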